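\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage[margin=1in]{geometry}

\newtheorem{theo}{Theorem}[section]
\newtheorem{pro}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}

\def\bP{{\mathbb P}} \def\bE{{\mathbb E}} \def\bR{{\mathbb R}}
\def\bZ{{\mathbb Z}} \def\bN{{\mathbb N}}
\def\sA{{\cal A}} \def\sD{{\cal D}} \def\sE{{\cal E}} \def\sF{{\cal F}}
\def\sG{{\cal G}} \def\sI{{\cal I}} \def\sN{{\cal N}} \def\sQ{{\cal Q}}
\def\sR{{\cal R}} \def\sS{{\cal S}}
\def\eps{\varepsilon} \def\lam{\lambda} \def\gam{\gamma}
\def\osc{\mathop{\rm osc}\nolimits} \def\Cp{{\rm Cap}}
\def\proof{\smallskip\noindent{\it Proof. }}
\def\qed{\hfill$\square$\par\medskip}

\title{Scaling limit of the random walk and its heat kernel
on critical long range percolation in one dimension}
\author{Claude}
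\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the random walk on long range percolation on $\bZ$ with the critical
connection probabilities, of order $\beta|x-y|^{-2}$. For every $\beta>0$ we
prove that the effective resistance, the heat kernel and the walk have scaling
limits, with no passage to subsequences. In contrast with the case of slower
decay, the limit is not a stable process, but a Markov process in a random
medium determined by the long edges.
\end{abstract}

\section{Introduction}

The subject of this paper is the large scale behaviour of the random walk on a
one-dimensional long range percolation graph, in the borderline case where two
sites at distance $r$ are joined with probability about $\beta r^{-2}$.

The problem lies where two bodies of work meet. The first concerns walks whose
jump kernel $J(x,y)$ is controlled at every pair of points. On $\bZ$, the
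results of Barlow, Bass and Kumagai include the following. (See \cite{BBK} for
the definitions, and \cite{CKW} for later extensions.)

\begin{theo}
Let $0<\alpha<2$. The bound $J(x,y)\asymp|x-y|^{-1-\alpha}$ is equivalent to
the heat kernel estimate
$p_t(x,y)\asymp 1\wedge t^{-1/\alpha}\wedge t|x-y|^{-1-\alpha}$, and it implies
the parabolic Harnack inequality with time scale $r^\alpha$.
\end{theo}

They also show that the parabolic Harnack inequality forces a pointwise upper
bound on $J$. The second body of work concerns random kernels for which no such
bound holds. The basic example is long range percolation, where $J(x,y)$ is $0$
or $1$, independently for different pairs, with mean of order $|x-y|^{-s}$.
Crawford and Sly proved the following. (See \cite{CS} for exact statements, and
\cite{BT,BCKW} for higher dimensions.)

\begin{theo}
On $\bZ$, with all nearest neighbour edges present, the rescaled walk converges
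\\ (a) to a stable process of index $s-1$, if $1<s<2$;
\\ (b) to Brownian motion, if $s>2$.
\end{theo}

The remaining case $s=2$ was posed by Biskup, Chen, Kumagai and Wang as the
last, and in their view the most ambitious, of the problems in
\cite[Section 2.4]{BCKW}. They suggested that stable limits with indices in
$(1,2)$, depending on $\beta$, should appear. Since then Ding, Fan and Huang
\cite{DFH3} have found the order of growth of the resistance, Fan and Huang
\cite{FH} have determined the spectral dimension, and Fan, Huang and Kumagai
\cite{FHK} have shown that heat kernels and exit times fluctuate in a fixed
environment. A scaling limit is known for the graph distance \cite{DFH1}. Here
we obtain the scaling limit of the walk.

\medskip\noindent{\it 1. The graph.}
Fix $\beta>0$. Let $\Pi$ be a Poisson process on $\{(x,y)\in\bR^2:x<y\}$ with
intensity
$$\Lambda(dx\,dy)=\beta(y-x)^{-2}\,dx\,dy .$$
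We call the points $e=(x,y)$ of $\Pi$ {\sl links}, call $x,y$ the ends of $e$,
and put $|e|=y-x$. The graph $G_n$ has vertex set $\bZ$. The vertex $i$ is
identified with the cell $[i/n,(i+1)/n)$, and two distinct vertices are
adjacent if a link joins their cells. Since $\Lambda$ is invariant under
dilations, each $G_n$ has the law of $G=G_1$. In $G$ all nearest neighbour
edges are present, and the other edges are present independently, with
probabilities
$$1-\exp\Big(-\beta\int_i^{i+1}\!\!\int_j^{j+1}\frac{dx\,dy}{|x-y|^2}\Big)
\sim\frac{\beta}{|i-j|^2}.$$

\noindent{\it 2. Resistance.}
Every edge has unit conductance. We write $R_G$ for effective resistance in
$G$, and $R_{[i,j]}$ for effective resistance in the subgraph induced on
$[i,j]$. Put
$$a_n=\bE R_G(0,n).$$
The only result on this model that we use is the following part of
\cite[Theorem 1.1]{DFH3}.

\begin{theo}\label{input}
There is $\delta=\delta(\beta)\in(0,1)$ with these properties.
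\\ (a) $\bE R_{[0,m-1]}(0,m-1)\le cm^\delta$ for all $m\ge1$.
\\ (b) For each $\eta>0$ there is $c(\eta)>0$ such that for all $m\ge1$,
conditionally on there being no edge between $[-m,m]$ and $[-2m,2m]^c$, the
resistance between these two sets is at least $c(\eta)m^\delta$ with
probability at least $1-\eta$.
\end{theo}

\noindent{\it 3. The walk.}
Let either $\mu_i\equiv1$ or $\mu_i=\deg(i)$, and put $\bar\mu=\bE\mu_0$. Let
$X$ be the continuous time walk on $G_n$ which jumps from $i$ to each neighbour
at rate $1/\mu_i$. Its heat kernel is $p_t(i,j)=P^i(X_t=j)/\mu_j$. With
$T_n=\bar\mu\,n\,a_n$, set
$$X^n_t=n^{-1}X_{T_nt},\qquad
p^n_t(x,y)=\bar\mu\, n\,p_{T_nt}(\lfloor nx\rfloor,\lfloor ny\rfloor).$$

Our results are the following three theorems, which hold for every $\beta>0$.

\begin{theo}\label{main1}
There is a continuous pseudometric $\sR$ on $\bR$, which is a measurable
function of $\Pi$, such that as $n\to\infty$
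$$a_n^{-1}R_{G_n}(\lfloor nx\rfloor,\lfloor ny\rfloor)\longrightarrow\sR(x,y)$$
locally uniformly on $\bR^2$, in probability. Moreover:
\\ (a) almost surely, $\sR(x,y)=0$ if and only if $x=y$ or $x,y$ are the ends
of a link;
\\ (b) for $s>0$, $\sR(s\,\cdot,s\,\cdot)$ has the law of $s^\delta\sR$;
\\ (c) $a_n\asymp n^\delta$, and $a_{\lfloor sn\rfloor}/a_n\to s^\delta$ for
$s>0$.
\end{theo}

\begin{theo}\label{main2}
There is a continuous, symmetric, conservative transition density $q_t(x,y)$
with respect to Lebesgue measure, determined by $\sR$, such that:
\\ (a) $p^n\to q$ locally uniformly on $(0,\infty)\times\bR^2$, in probability;
\\ (b) given $\Pi$, the finite dimensional distributions of $X^n$ started at
$0$ converge, in probability, to those of the Markov process $Y$ started at $0$
with transition density $q$;
\\ (c) $|q_t(x,y)-q_t(x,y')|^2\le t^{-1}q_t(x,x)\,\sR(y,y')$.
\end{theo}

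\begin{theo}\label{main3}
Under the law averaged over $\Pi$, $Y$ is self-similar with index
$1/(1+\delta)$, and $\bP(Y_1\ge r)\ge c/r$ for all large $r$. In particular $Y$
is not a stable L\'evy process.
\end{theo}

\begin{rem}{\rm
1. For the single graph $G$, Theorems \ref{main1} and \ref{main2} give
convergence in distribution of the rescaled resistance, of the heat kernel, and
of the quenched laws. In particular the annealed finite dimensional
distributions converge.

\noindent 2. Under the averaged law $Y$ has stationary increments, because $X$
does when $\mu\equiv1$. Being self-similar, it is continuous in probability. By
\cite{CK} the annealed convergence therefore also holds on path space, for the
topology of convergence in measure.

\noindent 3. We treat the exactly self-similar connection probabilities, for
which Theorem \ref{input} is available. We do not prove that $a_n/n^\delta$
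converges.}
\end{rem}

The main step is to show that two subsequential limits of the energy are
proportional. We first show that they are comparable, and then that the best
upper and lower constants agree. This plan is due to Gwynne and Miller
\cite{GM}, for Liouville quantum gravity. It was used for the graph distance of
the present model in \cite{DFH1}, and for resistance forms on conformal loop
ensemble gaskets in \cite{MY}. The idea of subtracting one Dirichlet form from
another comes from \cite{BBKT}. Here both steps rest on one covering
inequality, which bounds energy by oscillations averaged over many scales. The
second step also uses the fact that adding a link acts on the limiting energy
space as an orthogonal projection of codimension one. The passage from
resistances to heat kernels is in the spirit of \cite{Cr,CH}.

Section 2 contains estimates on the graph, and Section 3 constructs the
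subsequential limits. The covering inequality is proved in Section 4 and
uniqueness in Section 5. Section 6 completes the proofs of Theorems \ref{main1}
and \ref{main2}, and Section 7 proves Theorem \ref{main3}.

The letter $c$ denotes a positive constant which may vary between occurrences.
We write $B(z,r)=[z-r,z+r]$, and $sI$ for the interval with the same centre as
$I$ and $s$ times the length. For an edge $b=\{u,v\}$ we put
$|\nabla f|(b)=|f(u)-f(v)|$, and for a function $\ell$ on edges
$\|\ell\|^2=\sum_b\ell(b)^2$. We often use the Mecke formula
\cite[Theorem 4.1]{LP}:
$$\bE\sum_{e\in\Pi}\Phi(e,\Pi)=\int\bE\,\Phi(e,\Pi+e)\,\Lambda(de),
\qquad\Phi\ge0 .$$

\section{Estimates on the graph}

In this section intervals are intervals of integers. Put
$\xi[i,j]=1+R_{[i,j]}(i,j)$, so that $\xi[i,l]\le\xi[i,j]+\xi[j+1,l]$.

\begin{lem}\label{mom}
Let $D_m=\max_{0\le i\le j<m}\xi[i,j]/((j-i+1)m)^{\delta/2}$. Then
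$\sup_m\bE D_m^p<\infty$ for every $p<\infty$.
\end{lem}

\proof We may take $p>2/\delta$. Let
$A(m)=\max_{l\le m}l^{-\delta}\|\xi[0,l-1]\|_p$, which is finite since
$\xi[0,l-1]\le l$. For $m\ge K$ cut $[0,m-1]$ into $K$ blocks of at most $2m/K$
points. Rosenthal's inequality says that
$\|\sum Z_i\|_p\le c_p\big(\sum\bE Z_i+(\sum\bE Z_i^p)^{1/p}\big)$ for
independent $Z_i\ge0$. With Theorem \ref{input}(a) it gives
$$\|\xi[0,m-1]\|_p\le c_p\big(cKm^\delta+K^{1/p}(2m/K)^\delta A(m)\big).$$
Fix $K$ with $c_pK^{1/p}(2/K)^\delta\le1/2$. Then $A(m)\le c+A(m)/2$, so $A$ is
bounded.

Let $\xi_s$ be the maximum of $\xi$ over the blocks $[a2^s,(a+1)2^s-1]$
contained in $[0,m-1]$. Then $\|\xi_s\|_p\le c(m2^{-s})^{1/p}2^{s\delta}$. Each
$[i,j]$ is a disjoint union of such blocks, with at most two of each size.
Hence $D_m\le2\sum_{2^s\le m}\xi_s(2^sm)^{-\delta/2}$, and
$\|D_m\|_p\le c\sum_{2^s\le m}(2^s/m)^{\delta/2-1/p}\le c$. \qed

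An edge joining $[-m,m]$ to $[-2m,2m]^c$ is called a {\sl bridge} of $[-m,m]$,
and similarly for translates. Conditioning on the absence of bridges amounts to
deleting them. So by Theorem \ref{input}(b), with probability at least $1-\eta$
there is $\phi:\bZ\to[0,1]$ such that
\begin{equation}\label{bridge}
\phi=1\hbox{ on }[-m,m],\quad \phi=0\hbox{ off }[-2m,2m],\quad
\sum_{b\hbox{\scriptsize\ not a bridge}}|\nabla\phi|(b)^2
\le c(\eta)^{-1}m^{-\delta}.
\end{equation}

\begin{lem}\label{cut}
For each $\eta>0$ there are $K,M$ such that, for all $m\ge1$, with probability
at least $1-\eta$ there is $\phi:\bZ\to[0,1]$ which equals $1$ on $[-m,m]$,
vanishes off $[-Km,Km]$, and satisfies $\|\nabla\phi\|^2\le Mm^{-\delta}$.
\end{lem}

\proof Let $F_s$ be the event that no link joins
$\{|x-\frac12|\le\frac32 2^sm\}$ to $\{|x-\frac12|\ge2^{s+1}m\}$. On $F_s$ the
interval $[-2^sm,2^sm]$ has no bridge. Dilation by $2$ is a mixing
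transformation of $\Pi$. So $(F_s)$ is a stationary ergodic sequence of events
of positive probability, whose law does not depend on $m$. Choose $s_0$ with
$\bP(\bigcup_{s=0}^{s_0}F_s)\ge1-\eta/2$, and apply (\ref{bridge}) to each
$2^sm$, $0\le s\le s_0$, with $\eta/(2s_0+2)$ in place of $\eta$. \qed

In particular $G$ is recurrent, so $X$ does not explode.

Let $I$ be an interval of $m$ points. A {\sl crossing} of $I$ is a
self-avoiding path which meets $I$, has its two end vertices outside $3I$, and
has all its other vertices in $3I$. Let $\kappa(I)$ be the infimum of
$m^\delta\|\ell\|^2$ over all $\ell\ge0$, supported on edges with an end in
$3I$, such that every crossing $\pi$ has length
$\ell(\pi):=\sum_{b\in\pi}\ell(b)\ge1$. This depends only on the links with an
end in the cells of $3I$.

\begin{lem}\label{kappa}
The family of random variables $\kappa(I)$ is tight.
\end{lem}

\proof Each $\kappa(I)$ is finite, so we may suppose that $m$ is large. Let
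$J\supset I$ be a translate of $[-m',m']$, $m'=\lceil m/2\rceil$, centred at a
midpoint of $I$. Let $\phi$ be the corresponding function from (\ref{bridge});
it vanishes off $3I$. Let $\Pi'$ be the set of links which produce bridges of
$J$. Its cardinality is Poisson, with mean bounded in $m$.

For $e\in\Pi'$ let $v_e$ be the vertex of $J$ containing an end of $e$. Apply
Lemma \ref{cut}, centred at $v_e$ and with $\lfloor m/2K\rfloor$ in place of
$m$, to the graph $G^e$ built from $\Pi-e$. By the Mecke formula, with
probability at least $1-c\eta$ this gives for every $e\in\Pi'$ a function
$\phi_e$ with $\phi_e(v_e)=1$, with $\phi_e=0$ off $3I$, and with energy in
$G^e$ at most $c'(\eta)m^{-\delta}$. Put
$$\ell=|\nabla\phi|\,1_{\{\hbox{\scriptsize not a bridge of }J\}}
+\sum_{e\in\Pi'}|\nabla\phi_e|\,1_{\{\hbox{\scriptsize edge of }G^e\}} .$$
A crossing which uses no bridge has length at least $1$, by the first term.
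Suppose a crossing uses the bridge produced by $e$. Then one of its two halves
starting from $v_e$ avoids that bridge. This half is a path in $G^e$ from $v_e$
to $(3I)^c$, so it has length at least $1$. Finally
$\|\ell\|\le c''(\eta)(1+|\Pi'|)m^{-\delta/2}$. \qed

\section{Subsequential limits}

Let $\sI$ be the set of compact intervals with dyadic rational endpoints. Let
$\sD_k$ be the set of intervals $[i2^{-k},(i+1)2^{-k}]$; these are the {\sl
dyadic intervals}. A sequence of positive integers $(n_j)$ is {\sl admissible}
if $2^j$ divides $n_j$. For $n=n_j$ with $j$ large, a given $I\in\sI$ is a
union of cells, apart from its right endpoint, which we assign to the last
cell. We regard functions on these cells as step functions on $I$, and put
$$\sE^n_I(f)=n^\delta\sum_{b\subset I}|\nabla f|(b)^2,$$
the sum being over edges of $G_n$. Let $R^n_I(x,y)$ be the effective resistance
for this form, and let $\kappa^n(I)$ be the quantity of Lemma \ref{kappa} for
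the cells of $I$.

Fix two admissible sequences $(n^1_j)$ and $(n^2_j)$. Consider $\Pi$, with the
vague topology, together with all the $R^n_I$ and $\kappa^n(I)$ for $n=n^1_j$
and for $n=n^2_j$. Interpolating $R^n_I$ to a continuous function changes it by
at most $2n^{-\delta}$. By Lemmas \ref{mom} and \ref{kappa} and the triangle
inequality, this countable family is tight as $j\to\infty$. We pass to a
subsequence and use Skorokhod's representation. Thus there are copies $\Pi_j$
of $\Pi$ such that, almost surely, $\Pi_j\to\Pi$ and the quantities built from
$\Pi_j$ converge:
$$R^{n^i_j}_I\to R^i_I\hbox{ uniformly},\qquad
\kappa^{n^i_j}(I)\to\kappa^i(I),\qquad i=1,2,\quad I\in\sI.$$
This setting is kept to the end of Section 5. We omit $i$ from statements which
hold for both values, and then write $n$ for $n^i_j$. Almost surely no link has
a dyadic rational end.

Each $R_I$ is a continuous pseudometric, and $R_I\le R_J$ on $J$ if
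$J\subset I$. For $J=[a,b]\in\sI$ put $\xi(J)=R_J(a,b)$; this is subadditive.
Let
$$D(I)=\sup_{J\in\sI,\,J\subset I}\xi(J)\,(|J||I|)^{-\delta/2}.$$
Then
\begin{equation}\label{holder}
R_I(x,y)\le D(I)\,(|x-y||I|)^{\delta/2},\qquad x,y\in I.
\end{equation}

For a finitely supported signed measure $\nu$ on $I$ of total mass zero, write
$|\nu|$ for its total variation, and put
$$g_\nu(x)=-\tfrac12\int R_I(x,y)\,\nu(dy),\qquad \|\nu\|_I^2=\nu(g_\nu)\ge0 .$$
For $f\in C(I)$ define
\begin{equation}\label{dual}
\sE_I(f)=\sup_\nu\big(2\nu(f)-\|\nu\|_I^2\big),\qquad
\sF_I=\{f:\sE_I(f)<\infty\}.
\end{equation}
By the standard theory of reproducing kernels, $\sF_I$ modulo constants is a
Hilbert space with squared norm $\sE_I$. The $g_\nu$ are dense in it, and
$\sE_I(g_\nu,f)=\nu(f)$. The same formulas connect $\sE^n_I$ with $R^n_I$. We
write $g_{xy}$ for $g_\nu$ when $\nu$ is the unit mass at $x$ minus the unit
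mass at $y$, so that $\sE_I(g_{xy})=R_I(x,y)$. By Cauchy--Schwarz and the
triangle inequality,
\begin{equation}\label{basic}
|f(x)-f(y)|^2\le R_I(x,y)\sE_I(f),\qquad
|g_\nu(x)-g_\nu(y)|\le\tfrac12|\nu|R_I(x,y).
\end{equation}
We say that $f\in C(I)$ {\sl respects} $\Pi$ if $f(x)=f(y)$ for every link
$(x,y)$ with both ends in $I$.

\begin{pro}\label{det}
Almost surely the following hold for all $I\in\sI$.
\\ (a) If $f_j\to f\in C(I)$ uniformly, then $\sE_I(f)\le\liminf\sE^n_I(f_j)$.
For each $f\in\sF_I$ there are $f_j\to f$ uniformly with
$\sE_I^n(f_j)\to\sE_I(f)$.
\\ (b) $\sE_I(\varphi\circ f)\le\sE_I(f)$ for every $1$-Lipschitz
$\varphi:\bR\to\bR$.
\\ (c) Every $f\in\sF_I$ respects $\Pi$. If $I$ is the union of adjacent
intervals $I',I''\in\sI$, and $f\in C(I)$ respects $\Pi$, then
$\sE_I(f)=\sE_{I'}(f)+\sE_{I''}(f)$.
\end{pro}

\proof The first part of (a) follows from (\ref{dual}). For the second part
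take $f_j=g^n_\nu$ if $f=g_\nu$, and use density and (\ref{basic}) in general.
Part (b) follows from (a).

A link $(x,y)$ of $\Pi$ in $I$ is a limit of links of $\Pi_j$, across which
$R^n_I\le n^{-\delta}$. So $R_I(x,y)=0$, which gives the first statement of
(c). The inequality $\sE_I\ge\sE_{I'}+\sE_{I''}$ follows from (a).

For the converse we may assume that $\sE_{I'}(f)$ and $\sE_{I''}(f)$ are
finite. Take approximating sequences on $I'$ and on $I''$ as in (a), and let
$f_j$ be the resulting step function on $I$. Let $z$ be the common endpoint.
Given $\eta>0$, choose $\eps$ with $|f-f(z)|<\eta$ on $I\cap B(z,2\eps)$. Only
finitely many links of length at least $\eps$ join $I'$ to $I''$. Let
$O\subset\bR$ be an open set of measure at most $3\eta$ which contains
$B(f(z),\eta)$ and the values of $f$ at the ends of these links. Put
$\varphi(t)=\int_0^t1_{O^c}$. For large $j$, the values of $f_j$ at the two
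ends of any edge from $I'$ to $I''$ lie in one component of $O$. Such edges
therefore contribute nothing to $\sE^n_I(\varphi\circ f_j)$. By (a),
$\sE_I(\varphi\circ f)\le\sE_{I'}(f)+\sE_{I''}(f)$. Now let $\eta\to0$, and use
the lower semicontinuity of (\ref{dual}). \qed

We need three more pieces of notation. First, let $\sS(I)$ be the
$\sigma$-field generated by the links with an end in $I$, the $R^i_J$ with
$J\subset I$, and the $\kappa^i(J)$ with $3J\subset I$, for $i=1,2$.

Second, let $\omega=(\Pi,(R^1_I,R^2_I)_{I\in\sI})$. For $e=(x,y)$, let
$\omega^e$ be obtained by adding $e$ to $\Pi$ and, for each $I$ containing $x$
and $y$, replacing both kernels $R_I$ by
\begin{equation}\label{short}
R_I(u,v)-\frac{(g_{xy}(u)-g_{xy}(v))^2}{R_I(x,y)}\qquad(0/0=0).
\end{equation}
This is the reproducing kernel formula for restricting $\sE_I$ to the subspace
$\{f:f(x)=f(y)\}$.

Third, for dyadic $J$ with midpoint $m_J$, let $\partial J$ consist of the
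endpoints of $J$ and the ends in $J$ of all links leaving $J$. This is a closed
set. Put
$$\Cp(J)=\inf\{\sE^1_J(f):f(m_J)=1,\ f=0\hbox{ on }\partial J\}>0 .$$

\begin{pro}\label{prob}
(a) The law of the limit is invariant under dyadic rational translations.
\\ (b) $\sup_I\bE D(I)^p<\infty$ for all $p$, and the $\kappa(I)$ form a tight
family.
\\ (c) If $I_1,\dots,I_m\in\sI$ have disjoint interiors and $Z_l\ge0$ is
$\sS(I_l)$-measurable, then $\bE\prod_lZ_l\le\prod_l(\bE Z_l^2)^{1/2}$.
\\ (d) $\bE\sum_{e\in\Pi}\Phi(e,\omega)=\int\bE\,\Phi(e,\omega^e)\Lambda(de)$
for all measurable $\Phi\ge0$.
\\ (e) There is $M_0$ such that $\bP(\Cp(J)\le M_0|J|^{-\delta})\ge1/2$ for all
dyadic $J$.
\end{pro}

\proof Part (a) holds before the limit, for large $j$, by admissibility. Part
(b) follows from Lemmas \ref{mom} and \ref{kappa} and Fatou's lemma.

(c) Finner's inequality \cite{Fi} gives the stated bound whenever the $Z_l$ are
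functions of a family of independent variables, each of which enters at most
two of the $Z_l$. Before the limit this applies if we group the links according
to the intervals containing their ends. The bound passes to the limit for
bounded continuous functions of finitely many generators of $\sS(I_l)$. It
extends to measurable functions by approximation.

(d) Add $e=(x,y)$ to $\Pi_j$, with $x,y\in I$. If the cells of $x$ and $y$ are
distinct and not yet adjacent, $R^n_I$ changes according to (\ref{short}), with
$R^n_I(x,y)+n^{-\delta}$ in the denominator. Otherwise it does not change, and
$R^n_I(x,y)\le n^{-\delta}$. The subtracted term is never larger than
$R^n_I(x,y)$. So in either case the new kernel converges uniformly to
(\ref{short}). Hence the Mecke formula passes to the limit for bounded
continuous $\Phi$ with compact support in $e$. Such $\Phi$ determine the two
measures in question.

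(e) Apply Lemma \ref{cut} with $\eta=1/2$, centred at $m_J$, and with
$m=\lfloor n|J|/4K\rfloor$. With probability at least $1/2$, for infinitely
many $j$ there is $\phi_j$ equal to $1$ near $m_J$, vanishing off $\frac23J$,
and with $n^\delta\|\nabla\phi_j\|^2\le M_0|J|^{-\delta}$. By (\ref{basic}) a
subsequence converges uniformly to a continuous function. Since
$|\nabla\phi_j|\le cn^{-\delta/2}$ on every edge, the limit vanishes on
$\partial J$. Now use Proposition \ref{det}(a). \qed

\section{A covering inequality}

Fix $I_0\in\sI$, and let $\bZ_N=I_0\cap2^{-N}\bZ$. Constants do not depend on
$I_0$, although the meaning of `large $N$' does. For dyadic $I$ put $I^*=21I$.
For $k\ge1$, the {\sl ring} $\sA_k(z)$ is the set of $I\in\sD_k$ which meet the
annulus
$$A_k(z)=\{y:4\cdot2^{-k}\le|y-z|\le8\cdot2^{-k}\}.$$
It has at most $12$ members. For $I\in\sA_k(z)$,
$$3I\subset\{y:2\cdot2^{-k}\le|y-z|\le10\cdot2^{-k}\},\qquad
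B(z,2^{-k})\subset I^*\subset B(z,19\cdot2^{-k}).$$

\begin{lem}\label{ring}
For each dyadic $I$ let $\zeta_I\ge0$ be $\sS(3I)$-measurable, with
$\bE e^{\zeta_I}\le2$. Almost surely, for all large $N$ and all $z\in\bZ_N$,
$$\sum_{k\le N}\sum_{I\in\sA_k(z)}\zeta_I\le216N .$$
\end{lem}

\proof Split the intervals into $36$ classes, according to $k$ modulo $3$ and
their position in the ring. Within a class the intervals $3I$ are disjoint. By
H\"older's inequality and Proposition \ref{prob}(c), the sum $\Sigma$ satisfies
$\bE e^{\Sigma/72}\le2^{N/2}$. So $\bP(\Sigma>216N)\le2^{N/2}e^{-3N}$. Sum over
$z$ and use Borel--Cantelli. \qed

We shall apply this with $\zeta_I$ equal to $\theta$ times the indicator of an
event of probability at most $e^{-\theta}$. The conclusion is then that such an
event occurs in at most $216N/\theta$ of the first $N$ rings.

\begin{lem}\label{nest}
For each $\alpha>0$ there is $M$ such that almost surely, for all large $N$ and
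all $z\in\bZ_N$, at most $\alpha N$ of the rings $\sA_k(z)$, $k\le N$, contain
an interval $I$ with $D(I^*)>M$.
\end{lem}

\proof Let $k\ge3$ and $I\in\sA_k(z)$. The annuli $A_l(z)$, $l\ge k-2$, cover
$I^*\setminus\{z\}$. By subadditivity of $\xi$, and since $\xi(J)\to0$ as $J$
shrinks to $z$,
\begin{equation}\label{nest1}
D(I^*)\le\sum_{l\ge k-2}2^{-(l-k)\delta/2}\sum_{I'\in\sA_l(z)}D(I').
\end{equation}
Take $\theta>432(1\vee2/\alpha)$, and let $\chi_{I'}$ be the number of integers
$s\ge0$ with $D(I')>M'2^{s\delta/4}$. By Proposition \ref{prob}(b) we can
choose $M'$ so that $\bE e^{\theta\chi_{I'}}\le2$ for all $I'$. Apply Lemma
\ref{ring} to $\theta\chi_{I'}$.

Let $M$ be a large multiple of $M'$. If $D(I^*)>M$, then by (\ref{nest1}) there
are $l\ge k-2$ and $I'\in\sA_l(z)$ with $\chi_{I'}\ge l-k+3$. If $l>2N$ this is
impossible, because Lemma \ref{ring} at level $l$ gives $\chi_{I'}<l/2$. Each
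$I'$ accounts for at most $\chi_{I'}$ values of $k$. So Lemma \ref{ring} at
level $2N$ bounds the number of such $k\ge3$ by $432N/\theta\le\alpha N/2$.
\qed

A path can pass through $z$ and miss many rings by using long links. However, a
self-avoiding path needs two such links, one to arrive and one to leave. Put
$\gam=\delta/20$. Given an integer $L\ge1$, we say that a link {\sl jumps} the
scale $k$ at $z$ if it joins $B(z,4\cdot2^{-k})$ to the complement of
$B(z,8\cdot2^{L-k})$. We call $z\in\bZ_N$ {\sl exceptional} if at least
$(\frac12-\gam)N$ of the scales $1\le k\le N$ are each jumped at $z$ by two or
more links.

\begin{lem}\label{jump}
There is $L$ such that almost surely, for all large $N$, at most $2^{4\gam N}$
points of $\bZ_N$ are exceptional.
\end{lem}

\proof Fix $z$, and let $w(e)$ be the number of scales in $[1,N]$ which $e$
jumps. If $w(e)\ge s\ge1$, then for some $k\le N$ the link $e$ joins
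$B(z,4\cdot2^{-k})$ to the complement of $B(z,8\cdot2^{L-k+s-1})$. Hence
$\Lambda(w\ge s)\le8\beta N2^{-L-s}$. Let $W=\sum_{e\in\Pi}w(e)$ and
$a=2^{1-\gam/2}$. If $L$ is large, then
$$\bE a^W=\exp\int(a^w-1)\,d\Lambda\le\exp(c\,2^{-L}N)\le2^{\gam N/2}.$$
If $z$ is exceptional then $W\ge(1-2\gam)N$, which has probability at most
$2^{-(1-3\gam)N}$. Now use Markov's inequality and Borel--Cantelli. \qed

This $L$ is fixed from now on. Let $\sG$ be a family of dyadic intervals and
let $\sN\subset\bN$ be infinite. We say that $\sG$ is {\sl thick along $\sN$}
if, for all large $N\in\sN$ and all $z\in\bZ_N$, at least $\frac12(1-\gam)N$ of
the integers $k\in(L,N]$ satisfy
$$\sA_{k-L}(z)\cup\dots\cup\sA_k(z)\subset\sG .$$
We write $\sG_N$ for the set of $I\in\sG$ with $I^*\subset I_0$ and
$2^{-N}\le|I|\le2^{-\sqrt N}$.

\begin{pro}\label{cover}
There is a constant $C_0$ such that almost surely the following holds. If $\sG$
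is thick along $\sN$, and $f:I_0\to\bR$ is H\"older continuous of order
$\delta/4$ and respects $\Pi$, then
$$\sE_{I_0}(f)\le C_0\liminf_{N\in\sN}\frac1N
\sum_{I\in\sG_N}|I|^{-\delta}(\osc_{I^*}f)^2 .$$
\end{pro}

\proof By Proposition \ref{prob}(b) and Lemma \ref{ring} there is a constant
$M_1$ such that, for large $N$ and all $z\in\bZ_N$, at most $\gam N/(4L+4)$ of
the first $N$ rings contain an $I$ with $\kappa(I)\ge M_1$. Let
$\sG'_N=\{I\in\sG_N:\kappa(I)<M_1\}$.

Fix $\eta>0$, then a large $N\in\sN$, and then a large $j$. We work in the
subgraph induced on $I_0$ of the graph $G_n$ built from $\Pi_j$, and evaluate
$f$ at the left endpoints of cells. Let $\eps_j$ be the maximum of $|\nabla f|$
over this subgraph. Since $f$ is continuous and respects $\Pi$, we have
$\eps_j\to0$. For $I\in\sG_N'$ choose $\ell_I$ as in the definition of
$\kappa^n(I)$, with $n^\delta\|\ell_I\|^2\le M_1|I|^{-\delta}$. Put
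$$\rho_I=\osc_{I^*}f+2\eps_j,\qquad c_1=\frac{8(L+1)}\gam,\qquad
\ell=\frac{c_1}N\sum_{I\in\sG'_N}\rho_I\ell_I .$$
We claim that every self-avoiding path $\pi$, from $x$ to $y$ say, satisfies
\begin{equation}\label{claim}
\ell(\pi)\ge|f(x)-f(y)|-9\eta .
\end{equation}

Start with the interval between $f(x)$ and $f(y)$. Remove the points within
$\eta$ of the values of $f$ at $x$, at $y$ and at the endpoints of $I_0$.
Remove also the points within $\eps_j$ of $f(I_0\cap B(z,2^{-N}))$ for some
exceptional $z$. By Lemma \ref{jump} the second set removed has measure at most
$2^{4\gam N}(c_f2^{-N\delta/4}+2\eps_j)$, where $c_f$ depends on $f$. This is
at most $\eta$, since $4\gam<\delta/4$. So the remaining set $H$ has measure at
least $|f(x)-f(y)|-9\eta$.

Let $t\in H$. Some vertex $v$ of $\pi$ has $|f(v)-t|\le\eps_j$. Choose
$z\in\bZ_N$ such that the cell $v$ lies in $B(z,2^{-N})$; then $z$ is not
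exceptional. By uniform continuity, the distances from $z$ to $x$, to $y$ and
to the endpoints of $I_0$ are bounded below in terms of $\eta$ and $f$ only. So
for $N$ large they exceed $20\cdot2^{-\sqrt N}$.

Consider the $k\in[\sqrt N+L,N]$ which are jumped at $z$ by at most one link of
$\Pi$, and for which $\sA_{k-L}(z),\dots,\sA_k(z)$ are all contained in
$\sG'_N$. Their number is at least
$$\tfrac12(1-\gam)N-(\tfrac12-\gam)N-\tfrac14\gam N-\sqrt N-L\ge\gam N/8 .$$
For each such $k$, the path $\pi$ visits $A_{k-L}(z)\cup\dots\cup A_k(z)$.
Otherwise its two halves from $v$ would contain two distinct edges, and hence
there would be two links of $\Pi_j$ inside $I_0$ jumping the scale $k$ at $z$.
For large $j$ the same would be true of $\Pi$.

It follows that $\pi$ visits at least $N/c_1$ different intervals $I\in\sG'_N$
with $v\in I^*$ and $x,y\notin3I$. For each of these, $\pi$ contains a crossing
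of $I$, so $\ell_I(\pi)\ge1$. Also $t$ lies in the $\eps_j$-neighbourhood of
$f(I^*)$, which is an interval of length $\rho_I$. Integrating over $t\in H$
gives $|H|N/c_1\le\sum_I\rho_I\ell_I(\pi)$, which proves (\ref{claim}).

Let $d_\ell$ be the path distance defined by $\ell$, and let
$f_j(x)=\min_y(f(y)+d_\ell(x,y))$. Then $|\nabla f_j|\le\ell$, and
$f-9\eta\le f_j\le f$ on vertices by (\ref{claim}). An edge lies in the support
of $\ell_I$ for at most $6$ intervals of each size. So by Cauchy--Schwarz,
$$\sE^n_{I_0}(f_j)\le\frac{6c_1^2M_1}N\sum_{I\in\sG_N}|I|^{-\delta}\rho_I^2 .$$
Apply the discrete form of (\ref{dual}) to $f_j$ and let $j\to\infty$. For each
$\nu$ we get
$$2\nu(f)-\|\nu\|^2_{I_0}\le18\eta|\nu|+
\frac{6c_1^2M_1}N\sum_{I\in\sG_N}|I|^{-\delta}(\osc_{I^*}f)^2 .$$
Let $N\to\infty$ in $\sN$, then $\eta\to0$, and take the supremum over $\nu$.
\qed

\begin{cor}\label{comp}
There is a constant $C$ such that almost surely
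$C^{-1}\sE^1_I\le\sE^2_I\le C\sE^1_I$ for all $I\in\sI$. In particular
$\sF^1_I=\sF^2_I$.
\end{cor}

\proof By Lemma \ref{nest}, $\sG=\{I:D^1(I^*)\le M\}$ is thick along $\bN$ for
a suitable $M$. Let $f\in\sF^1_{I_0}$. By (\ref{holder}), (\ref{basic}) and
Proposition \ref{det}(c), $f$ satisfies the hypotheses of Proposition
\ref{cover}, and $|I|^{-\delta}(\osc_{I^*}f)^2\le cM\sE^1_{I^*}(f)$ for
$I\in\sG_N$. By additivity, the sum of $\sE^1_{I^*}(f)$ over the intervals of
one size is at most $21\sE^1_{I_0}(f)$. Proposition \ref{cover} for $\sE^2$ now
gives $\sE^2_{I_0}(f)\le C\sE^1_{I_0}(f)$. Interchange the indices for the
other bound. \qed

\section{Uniqueness}

\begin{theo}\label{uniq}
There is a constant $c_*\in(0,\infty)$ such that almost surely
$\sE^2_I=c_*\sE^1_I$ for all $I\in\sI$.
\end{theo}

Let $c_*$ be the largest and $C_*$ the smallest deterministic constant such
that, almost surely, $c_*\sE^1_I\le\sE^2_I\le C_*\sE^1_I$ for all $I$. By
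Corollary \ref{comp} and Proposition \ref{prob}(e), $0<c_*\le C_*<\infty$.
Throughout this section we suppose that $c_*<C_*$ and seek a contradiction. The
symbols $\sE,R,D,g$ refer to the first limit. On $\sF_I$ define
$$\sQ^+_I=\frac{C_*\sE^1_I-\sE^2_I}{C_*-c_*},\qquad
\sQ^-_I=\frac{\sE^2_I-c_*\sE^1_I}{C_*-c_*}.$$
These are non-negative quadratic forms, additive in $I$, with sum $\sE_I$. We
shall show that one of them dominates a positive multiple of $\sE$.

When $\Cp(J)<\infty$, let $\psi_J$ be the minimizer in its definition. Let
$U^\pm_J\in\sS(J)$ be the event
$$\Cp(J)\le M_0|J|^{-\delta},\qquad\sQ^\pm_J(\psi_J)\ge\tfrac12\Cp(J).$$
By Proposition \ref{prob}(a), its probability depends only on $|J|$. Let
$S^\pm$ be the set of $k\ge1$ such that $\bP(U^\pm_J)\ge1/4$ for $J\in\sD_k$.
By Proposition \ref{prob}(e), $S^+\cup S^-$ contains every $k\ge1$. So for one
of the two signs the set
$$\sN=\{N:|S^\pm\cap[1,N]|\ge N/2\}$$
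is infinite. Fix that sign, and drop it from the notation.

\begin{lem}\label{thick}
There are constants $M,L'$ with the following property. Let $\sG$ be the family
of dyadic $I$ such that $D(I^*)\le M$, and such that $U_J$ occurs for some
dyadic $J\subset I$ with $|J|\ge2^{-L-L'}|I|$. Then almost surely $\sG$ is
thick along $\sN$, for every $I_0$.
\end{lem}

\proof Put $\alpha=\gam/(8L+8)$, and take $M$ from Lemma \ref{nest}. Choose
$L'\ge1$ with $(3/4)^{2^{L'-1}}\le e^{-216/\alpha}$. Call $l$ useful if
$l+L'+s\in S$ for some $0\le s\le L$. If $l$ is useful and $I\in\sD_l$, then by
Proposition \ref{prob}(c) the probability that $I$ contains no suitable $J$ is
at most $(3/4)^{2^{L'-1}}$. By Lemmas \ref{ring} and \ref{nest}, for large $N$
and $z\in\bZ_N$, at most $2\alpha N$ useful $l\le N$ have
$\sA_l(z)\not\subset\sG$.

If $k+L'\in S$, then $k-L,\dots,k$ are all useful. So for large $N\in\sN$ the
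number of $k$ required in the definition of thickness is at least
$N/2-L-L'-2\alpha(L+1)N\ge\frac12(1-\gam)N$. \qed

From here on $g_{xy}$ is formed in $\sF_{I_0}$. For $h\in\sF_{I_0}$ let
\begin{equation}\label{proj}
h^{xy}=h-\frac{h(x)-h(y)}{R_{I_0}(x,y)}\,g_{xy}\qquad(0/0=0).
\end{equation}
This is the orthogonal projection of $h$ onto $\{f:f(x)=f(y)\}$.

\begin{lem}\label{local}
There is a constant $c$ such that, if $I\in\sG$, $I^*\subset I_0$,
$h\in\sF_{I_0}$ and $0<\eps<1$, then
$$|I|^{-\delta}(\osc_{I^*}h)^2\le c\eps^{\delta/2}\sE_{I^*}(h)
+\frac c\eps\Big(\sQ_{I^*}(h)+|I|^{-2}\int_{I^*}\!\int_{I^*}
\sQ_{I^*}(h^{xy})\,dx\,dy\Big).$$
\end{lem}

\proof Put $r=|I|$ and $\rho(x,y)=\sQ_{I^*}(g_{xy})^{1/2}$ for $x,y\in I^*$.
Since $g_{xy}+g_{yz}=g_{xz}$, $\rho$ is a pseudometric. By (\ref{holder}),
\begin{equation}\label{rhoup}
\rho(x,y)^2\le R_{I_0}(x,y)\le R_{I^*}(x,y)\le c\,(r|x-y|)^{\delta/2}.
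\end{equation}

We first show that $\rho$ is not small everywhere. Let $J\subset I$ be as in
Lemma \ref{thick}, and write $\psi=\psi_J$, $m=m_J$. For $f\in\sF_J$,
\begin{equation}\label{equil}
\sE_J(\psi,f)\le s\,\Cp(J),\qquad\hbox{where }
s=\max_{u\in\partial J}|f(u)-f(m)| .
\end{equation}
Indeed $f_1=f-f(m)+s(1-\psi)$ vanishes at $m$ and is non-negative on
$\partial J$. So for $t>0$ the function $(\psi-tf_1)_+$ competes in the
definition of $\Cp(J)$. By Proposition \ref{det}(b),
$\sE_J(\psi-tf_1)\ge\sE_J(\psi)$. Hence $\sE_J(\psi,f_1)\le0$, which is
(\ref{equil}).

Extend $\psi$ by zero to $I_0$. It respects $\Pi$, so by Proposition
\ref{det}(c) it lies in $\sF_{I_0}$, with
$\sE_{I_0}(\psi,\cdot)=\sE_J(\psi,\cdot)$ and $\sQ_{I^*}(\psi)=\sQ_J(\psi)$.
Choose $f\in\sF_{I_0}$ with $\sE_{I_0}(f,\cdot)=\sQ_{I^*}(\psi,\cdot)$. Then
$f(u)-f(m)=\sQ_{I^*}(\psi,g_{um})$, and (\ref{equil}) gives
$$\sQ_{I^*}(\psi)\le\Cp(J)\,\sQ_{I^*}(\psi)^{1/2}
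\max_{u\in\partial J}\rho(u,m).$$
Since $U_J$ occurs, there is $u\in I$ with $\rho(u,m)^2\ge1/(2\Cp(J))$. Thus
$\rho(u,m)\ge4\sigma$, where $\sigma=cr^{\delta/2}$.

By (\ref{rhoup}) there are intervals $B_u,B_m\subset I^*$, of length $cr$ and
centred at $u$ and $m$, on which $\rho(u,\cdot)\le\sigma$ and
$\rho(m,\cdot)\le\sigma$ respectively. Then $\rho\ge\sigma$ on $B_u\times B_m$.
Also, for each $x\in I^*$, we have $\rho(x,\cdot)\ge\sigma$ on all of $B_u$ or
on all of $B_m$. Let $h_u,h_m$ be the averages of $h$ on these two intervals,
and put
$$W=r^{-2}\int_{I^*}\!\int_{I^*}(h(x)-h(y))^2\rho(x,y)^2\,dx\,dy .$$
By Jensen's inequality, both $(h_u-h_m)^2$ and
$r^{-1}\int_{I^*}(h-h_u)^2\wedge(h-h_m)^2$ are at most $cr^{-\delta}W$. Hence
$$r^{-1}\int_{I^*}(h-h_u)^2\le cr^{-\delta}W .$$
Compare $h(x)$ with the average of $h$ over an interval of length $\eps r$
containing $x$. Using (\ref{basic}) and (\ref{rhoup}) we get
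$$(\osc_{I^*}h)^2\le c\eps^{\delta/2}r^\delta\sE_{I^*}(h)
+c\eps^{-1}r^{-\delta}W .$$
Finally, by (\ref{proj}) and (\ref{rhoup}),
$$(h(x)-h(y))^2\rho(x,y)^2=R_{I_0}(x,y)^2\,\sQ_{I^*}(h-h^{xy})
\le cr^{2\delta}\big(\sQ_{I^*}(h)+\sQ_{I^*}(h^{xy})\big).$$
Substituting this in $W$ proves the lemma. \qed

\noindent{\it Proof of Theorem \ref{uniq}.}
Fix $I_0$ and a deterministic $\nu$ on $I_0$, and let $h=g_\nu\in\sF_{I_0}$.
Write $\sE,\sQ$ for $\sE_{I_0},\sQ_{I_0}$. No constant below depends on $I_0$
or $\nu$. Let $\sum'$ denote the sum over dyadic $I$ with $I^*\subset I_0$ and
$2^{-N}\le|I|\le2^{-\sqrt N}$, and put
$$V_N=\frac1N{\sum}'|I|^{-2}\int_{I^*}\!\int_{I^*}\sQ_{I^*}(h^{xy})\,dx\,dy .$$
Combine Proposition \ref{cover} with Lemmas \ref{thick} and \ref{local}. Choose
$\eps$ so small that the terms $\sE_{I^*}(h)$ contribute at most
$\frac12\sE(h)$. This gives
\begin{equation}\label{EQT}
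\sE(h)\le c\,\sQ(h)+c\liminf_{N\in\sN}V_N\qquad\hbox{a.s.}
\end{equation}

We estimate $V_N$ by the Mecke formula. If $e$ has ends $x,y\in I^*$, then in
the configuration $\omega^e$ the forms on $I_0$ and on $I^*$ are restrictions
of those in $\omega$. So the function $g_\nu$ for $\omega^e$ is $h^{xy}$, up to
an additive constant, and
\begin{equation}\label{key}
\big[\sQ_{I^*}(h)\big](\omega^e)=\sQ_{I^*}(h^{xy}),
\end{equation}
where the right side is computed in $\omega$.

Let $\Psi(\omega)=\Psi_0(\sE(h),\sQ(h))$, where $\Psi_0\ge0$ is continuous with
compact support. By (\ref{basic}),
$$\sE(h-h^{xy})=\frac{(h(x)-h(y))^2}{R_{I_0}(x,y)}\le|\nu|^2R_{I_0}(x,y).$$
Hence $\Psi(\omega^e)\to\Psi(\omega)$ as $|e|\to0$, uniformly over $e$ with
ends in $I_0$. Let $V'_N$ be $V_N$ with the factor $\Psi(\omega^e)$ inserted in
the integrand, where $e$ has ends $x,y$. Then
$\Psi\cdot\liminf V_N\le2\liminf V'_N$ on $\{\Psi>0\}$. By (\ref{EQT}) and
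Fatou's lemma,
\begin{equation}\label{fatou}
\bE[\Psi\,\sE(h)]\le c\,\bE[\Psi\,\sQ(h)]+c\liminf_{N\in\sN}\bE V'_N .
\end{equation}
By (\ref{key}), Proposition \ref{prob}(d) and the additivity of $\sQ$,
$$\bE V'_N=\frac2\beta\,\bE\Big[\frac\Psi N{\sum}'\sQ_{I^*}(h)
\sum_{e\in\Pi,\ e\subset I^*}\frac{|e|^2}{|I|^2}\Big]
\le\frac2\beta\,\bE[\Psi\,\sQ(h)\,Z_N],$$
where $e\subset I^*$ means that both ends of $e$ lie in $I^*$, and
$$Z_N=\max_{J\in\sD_N,\ J\subset I_0}\frac1N\sum_{e\in\Pi}w_J(e),\qquad
w_J(e)={\sum}'\frac{|e|^2}{|I|^2}\,1_{\{J\subset I^*,\ e\subset I^*\}} .$$
At most $21$ intervals of each size contribute to $w_J$, and only sizes
$|I|\ge|e|/21$ do so. Therefore $w_J\le c$ and $\int w_J\,d\Lambda\le cN$. It
follows that $\bE e^{NZ_N}\le|I_0|2^Ne^{c_2N}$ for some constant $c_2$, and so
$\bE(Z_N-c_2-1)_+\to0$. Since $\Psi\,\sQ(h)$ is bounded, (\ref{fatou}) now
gives
$$\bE[\Psi\,\sE(h)]\le c_3\,\bE[\Psi\,\sQ(h)],$$
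where $c_3$ does not depend on $\Psi_0$. As $\Psi_0$ is arbitrary,
$\sE(h)\le c_3\sQ(h)$ almost surely.

Let $\nu$ run over the measures with rational atoms and masses. The
corresponding $g_\nu$ are dense in $\sF_{I_0}$, and $\sQ\le\sE$. So almost
surely $\sQ_{I_0}\ge c_3^{-1}\sE_{I_0}$ for every $I_0\in\sI$. If $\sQ=\sQ^+$
this contradicts the minimality of $C_*$. If $\sQ=\sQ^-$ it contradicts the
maximality of $c_*$. \qed

\section{Consequences of uniqueness}

We return to the original probability space. Put
$R^n(x,y)=n^{-\delta}R_{G_n}(\lfloor nx\rfloor,\lfloor ny\rfloor)$. By Lemma
\ref{mom} the $R^n$ are tight for locally uniform convergence, with all moments
bounded on compact sets. With Lemma \ref{cut} this shows that
$a_n\asymp n^\delta$.

Apply Lemma \ref{cut} with $m$ a large multiple of $n$. We find that for all
$A,\eta>0$ there is an integer $K$ such that, for every $n$, with probability
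at least $1-\eta$ there is a function $\chi$ on $G_n$ with
\begin{equation}\label{chi}
0\le\chi\le1,\quad\chi=1\hbox{ on }[-A,A],\quad\chi=0\hbox{ off }[-K,K],\quad
(n^\delta\vee a_n)\|\nabla\chi\|^2\le\eta .
\end{equation}
Let $x,y\in[-A,A]$. Take the minimum of $\chi$ and the optimal potential for
$R^n_{[-K,K]}(x,y)$, and extend it by zero. This gives
\begin{equation}\label{loc}
\frac1{R^n_{[-K,K]}(x,y)}\le\frac1{R^n(x,y)}\le\frac1{R^n_{[-K,K]}(x,y)}+\eta .
\end{equation}
So $R^n_{[-K,K]}-R^n\to0$ as $K\to\infty$, locally uniformly, in probability,
and uniformly in $n$.

We also use a standard consequence of Lusin's theorem. If $\Pi_j\to\Pi$ almost
surely, each $\Pi_j$ has the law of $\Pi$, and $F$ is a measurable map into a
Polish space, then
\begin{equation}\label{lusin}
F(\Pi_j)\to F(\Pi)\quad\hbox{in probability.}
\end{equation}

\noindent{\it Proof of Theorem \ref{main1}.}
Take two admissible sequences. By Theorem \ref{uniq} and (\ref{loc}), along a
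subsequence $R^{n^1_j}-c_*R^{n^2_j}\to0$ locally uniformly, in probability.
Taking expectations at $(0,1)$ shows that the ratio of the two values of
$a_n/n^\delta$ tends to $c_*$. So if $\hat R^n=n^\delta R^n/a_n$, then
$\hat R^{n^1_j}-\hat R^{n^2_j}\to0$ along that subsequence. Since the two
sequences were arbitrary, $\hat R^{2^j}$ is Cauchy in probability. Its limit
$\sR=\sR_\Pi$ is also the limit along every admissible sequence.

For general $n$, let $\tilde n$ be the least multiple of
$2^{\lfloor\frac12\log_2n\rfloor}$ with $\tilde n\ge n$, and put
$s_n=n/\tilde n\to1$. Every sequence of such $\tilde n$ tending to infinity has
an admissible subsequence. The graph $G_n$ built from $\Pi$ is the graph
$G_{\tilde n}$ built from $s_n\Pi$. Also
$|a_{\tilde n}-a_n|\le c(\tilde n-n)^\delta=o(a_n)$. Hence
$\hat R^n-\sR_{s_n\Pi}(s_n\cdot,s_n\cdot)\to0$ in probability, and
$\hat R^n\to\sR$ by (\ref{lusin}).

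For an integer $k\ge2$, the graph $G_{kn}$ built from $\Pi$ is the graph $G_n$
built from $k\Pi$. So $a_{kn}/a_n$ converges to a constant $b_k$, and
$\sR(k\,\cdot,k\,\cdot)$ has the law of $b_k\sR$. Since
$b_k^l\asymp k^{l\delta}$ as $l\to\infty$, we have $b_k=k^\delta$. This proves
(b) for rational $s$, and then for all $s$ by continuity. Part (c) follows,
since $a_{\lfloor sn\rfloor}/a_n\to\bE\sR(0,s)=s^\delta$.

For (a) we may work in the setting of Section 3, where $\sR$ is a constant
multiple of $\lim_KR_{[-K,K]}$. We have seen that it vanishes across links.
Suppose that $x\ne y$ are not the ends of a link. Choose $\eps<|x-y|/4$ so that
no link joins $B(x,2\eps)$ to $B(y,2\eps)$, and choose $k$ with
$3\cdot2^{-k}<\eps$. For large $j$, every self-avoiding path from $x$ to $y$ in
$[-K,K]$ visits a vertex outside $B(x,\eps)\cup B(y,\eps)$. It therefore
contains a crossing of some $I\in\sD_k$ with $I\subset[-K,K]$. Let $\ell$ be
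the sum, over these finitely many $I$, of nearly optimal $\ell_I$ for
$\kappa^n(I)$. Then $d_\ell(x,y)\ge1$, while the function $d_\ell(x,\cdot)$ has
$\sE^n_{[-K,K]}$-energy bounded in $j$. So $R_{[-K,K]}(x,y)>0$ for all large
$K$. Almost surely, for each $A$, the limiting form of (\ref{loc}) holds with
$\eta=1$ for some large $K$. Hence $\sR(x,y)>0$. \qed

\noindent{\it Proof of Theorem \ref{main2}.}
Put $\mu^n=(\bar\mu n)^{-1}\sum_i\mu_i\delta_{i/n}$. By the ergodic theorem
$\mu^n$ converges vaguely to Lebesgue measure, in probability. The process
$X^n$ has Dirichlet form $\sE^n(f)=a_n\|\nabla f\|^2$ on $L^2(\mu^n)$, heat
kernel $p^n$ and resistance $\hat R^n$.

Pass to a subsequence, and apply Skorokhod's representation to $\Pi$,
$\hat R^n$, $\mu^n$ and the minimal energies in (\ref{chi}), truncated at $1$,
for integer $A<K$. We may then assume that, almost surely, $\hat R^n\to\sR$,
$\mu^n\to dx$, and for all $A,\eta$ there is $K$ such that (\ref{chi}) holds
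for all large $n$. We shall prove almost sure convergence of $p^n$ to a kernel
determined by $\sR$. By (\ref{lusin}) this implies (a).

Define $\sE$ on $C(\bR)$ from $\sR$ as in (\ref{dual}). The proof of
Proposition \ref{det}(a) applies, with locally uniform convergence. For
$\lam>0$, the resolvent kernel $u^n_\lam(x,\cdot)$ of $X^n$ minimizes
$$\Phi^n(f)=\sE^n(f)+\lam\int f^2d\mu^n-2f(x).$$
Let $\Phi$ be the corresponding functional for $\sE$ and Lebesgue measure. It
is strictly convex. By (\ref{basic}), applied on $B=[x,x+1]$,
\begin{equation}\label{ures}
\sE^n(u^n_\lam(x,\cdot))\le u^n_\lam(x,x)
=\sup_f\frac{f(x)^2}{\sE^n(f)+\lam\int f^2d\mu^n}
\le\frac2{\lam\mu^n(B)}+2\max_{B\times B}\hat R^n .
\end{equation}
So the symmetric kernels $u^n_\lam$ are locally bounded and asymptotically
equicontinuous. Any subsequential limit $u$ satisfies
$\Phi(u(x,\cdot))\le\liminf\min\Phi^n$.

Conversely, suppose that $\Phi(f)<\infty$. Take $f_n\to f$ locally uniformly
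with $\sE^n(f_n)\to\sE(f)$. Take $\chi$ as in (\ref{chi}) with $A>|x|$, and let
$a>|f(x)|$. The function $\tilde f_n=(-a\chi)\vee(f_n\wedge a\chi)$ is
supported in $[-K,K]$, equals $f_n$ at $x$ for large $n$, and satisfies
$|\tilde f_n|\le|f_n|$ and $\sE^n(\tilde f_n)\le\sE^n(f_n)+a^2\eta$. Hence
$\limsup\min\Phi^n\le\Phi(f)$. It follows that $u^n_\lam$ converges locally
uniformly to the kernel $u_\lam$ for which $u_\lam(x,\cdot)$ is the unique
minimizer of $\Phi$.

By the spectral theorem there are signed measures $\sigma^n_{xy}$ on
$[0,\infty)$ with
$$p^n_t(x,y)=\int e^{-ts}\sigma^n_{xy}(ds),\qquad
u^n_\lam(x,y)=\int\frac{\sigma^n_{xy}(ds)}{\lam+s},$$
and $\int(1+s)^{-1}|\sigma^n_{xy}|(ds)\le(u^n_1(x,x)u^n_1(y,y))^{1/2}$. The
functions $(1+s)/(\lam+s)$, $\lam>0$, span a dense subspace of $C[0,\infty]$.
Approximating $(1+s)e^{-ts}$ by their linear combinations, we see that $p^n$
converges locally uniformly to a continuous kernel $q$. This kernel is
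determined by the $u_\lam$, and hence by $\sR$. The spectral theorem also gives
\begin{equation}\label{pen}
\sE^n(p^n_t(x,\cdot))\le t^{-1}p^n_t(x,x),
\end{equation}
which with (\ref{basic}) yields (c).

It remains to show that no mass is lost. Let $P^n_t$ be the semigroup of $X^n$,
and put $v=\chi-P^n_t\chi$. By the spectral theorem $\sE^n(v)\le\sE^n(\chi)$
and $\int v^2d\mu^n\le t\,\sE^n(\chi)$. So if $\chi(x)=1$, then
\begin{equation}\label{exit}
P^x(X^n_t\notin{\rm supp}\,\chi)^2\le v(x)^2\le(1+t)\,u^n_1(x,x)\,\sE^n(\chi).
\end{equation}
Thus the laws of $X^n_t$ are tight, and $\int q_t(x,y)\,dy=1$ for all $t,x$.
The joint densities of $(X^n_{t_1},\dots,X^n_{t_m})$ therefore converge locally
uniformly to a probability density, namely the corresponding product of values
of $q$. This gives the Chapman--Kolmogorov equations for $q$, and proves (b).
\qed

\section{The limit is not stable}

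\noindent{\it Proof of Theorem \ref{main3}.}
By Theorem \ref{main1}(b) and the variational description of $u_\lam$, the
kernel $s\,q_{s^{1+\delta}t}(sx,sy)$ has the law of $q_t(x,y)$. So $Y$ is
self-similar with index $1/(1+\delta)$. A stable L\'evy process with this
scaling has index $1+\delta>1$, and hence has finite mean. It is therefore
enough to prove the tail bound. We take $\mu\equiv1$.

Let $r\ge2$, and consider a link $e=(x,y)$ with $x\in[0,\eps]$ and
$y\in[2r,3r]$, where $\eps<1$ is chosen below. By Lemma \ref{mom} there is $M$
such that, with probability at least $3/4$,
$\hat R^n(u,v)\le M(|u-v|+1/n)^{\delta/2}$ for all $u,v\in[0,1]$ and for all
$u,v\in[y,y+1]$. By (\ref{chi}), given $\eta$ there is $K$ such that, with
probability at least $3/4$, there are functions $\chi_0$ and $\chi_y$ which
equal $1$ on $[0,1]$ and on $[y,y+1]$ respectively, have energy at most $\eta$,
and are each supported on a set of $\mu^n$-measure at most $K$.

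Suppose that both events occur for $\Pi$, and consider the walk on the graph
built from $\Pi+e$. The resistance bounds still hold, so $u^n_1(0,0)\le c$ by
(\ref{ures}). The function $\chi=\chi_0\vee\chi_y$ has energy at most $2\eta$,
because it equals $1$ at both ends of $e$. Fix $\eta$ so small that
(\ref{exit}) gives $P^0(X^n_{1/2}\in{\rm supp}\,\chi)\ge1/2$. By
Cauchy--Schwarz, $p^n_1(0,0)\ge1/(8K)$.

Now fix $\eps$ so small that, for large $n$ and all $z\in[y,y+\eps]$,
$$\hat R^n(0,z)\le2M(\eps+1/n)^{\delta/2}+a_n^{-1}\le1/(32K).$$
By (\ref{pen}) and (\ref{basic}), $p^n_1(0,z)\ge\frac12p^n_1(0,0)$ for these
$z$. Hence $P^0(X^n_1\ge r)\ge\eps/(32K)$ for large $n$.

Let $H$ be the number of links in $[0,\eps]\times[2r,3r]$. It is Poisson, with
mean of order $1/r$. By the above and the Mecke formula,
$\bE[H\,P^0(X^n_1\ge r)]\ge c/r$. Since $H\le1+H(H-1)$,
$$\bE\,P^0(X^n_1\ge r)\ge c/r-c'/r^2 .$$
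Let $n\to\infty$ and use Theorem \ref{main2}(b). \qed

\begin{thebibliography}{BCKW}

\bibitem[BBK]{BBK} M.T. Barlow, R.F. Bass and T. Kumagai. Parabolic Harnack
inequality and heat kernel estimates for random walks with long range jumps.
{\it Math. Z.} {\bf 261} (2009), 297--320.

\bibitem[BBKT]{BBKT} M.T. Barlow, R.F. Bass, T. Kumagai and A. Teplyaev.
Uniqueness of Brownian motion on Sierpi\'nski carpets. {\it J. Eur. Math. Soc.}
{\bf 12} (2010), 655--701.

\bibitem[BT]{BT} N. Berger and Y. Tokushige. Scaling limits for random walks on
long range percolation clusters. Preprint, 2024.

\bibitem[BCKW]{BCKW} M. Biskup, X. Chen, T. Kumagai and J. Wang. Quenched
invariance principle for a class of random conductance models with long-range
jumps. {\it Probab. Theory Related Fields} {\bf 180} (2021), 847--889.
arXiv:2004.01971.

\bibitem[CKW]{CKW} Z.-Q. Chen, T. Kumagai and J. Wang. Stability of parabolic
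Harnack inequalities for symmetric non-local Dirichlet forms. {\it J. Eur.
Math. Soc.} {\bf 22} (2020), 3747--3803.

\bibitem[CS]{CS} N. Crawford and A. Sly. Simple random walk on long-range
percolation clusters II: scaling limits. {\it Ann. Probab.} {\bf 41} (2013),
445--502.

\bibitem[CK]{CK} H. Cremers and D. Kadelka. On weak convergence of integral
functionals of stochastic processes with applications to processes taking paths
in $L^E_p$. {\it Stochastic Process. Appl.} {\bf 21} (1986), 305--317.

\bibitem[Cr]{Cr} D.A. Croydon. Scaling limits of stochastic processes
associated with resistance forms. {\it Ann. Inst. Henri Poincar\'e Probab.
Stat.} {\bf 54} (2018), 1939--1968.

\bibitem[CH]{CH} D.A. Croydon and B.M. Hambly. Local limit theorems for
sequences of simple random walks on graphs. {\it Potential Anal.} {\bf 29}
(2008), 351--389.

\bibitem[DFH1]{DFH1} J. Ding, Z. Fan and L.-J. Huang. Uniqueness of the
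critical long-range percolation metrics. arXiv:2308.00621.

\bibitem[DFH2]{DFH3} J. Ding, Z. Fan and L.-J. Huang. The polynomial growth of
effective resistances in one-dimensional critical long-range percolation.
arXiv:2504.21378.

\bibitem[FH]{FH} Z. Fan and L.-J. Huang. Spectral dimensions for
one-dimensional critical long-range percolation. Preprint, 2025.

\bibitem[FHK]{FHK} Z. Fan, L.-J. Huang and T. Kumagai. Fluctuations of heat
kernels and exit times on random graphs and application to the critical
long-range percolation. arXiv:2611.09427.

\bibitem[Fi]{Fi} H. Finner. A generalization of H\"older's inequality and some
probability inequalities. {\it Ann. Probab.} {\bf 20} (1992), 1893--1901.

\bibitem[GM]{GM} E. Gwynne and J. Miller. Existence and uniqueness of the
Liouville quantum gravity metric for $\gamma\in(0,2)$. {\it Invent. Math.}
{\bf 223} (2021), 213--333.

\bibitem[LP]{LP} G. Last and M. Penrose. {\it Lectures on the Poisson Process.}
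Cambridge University Press, 2018.

\bibitem[MY]{MY} J. Miller and Y. Yuan. Existence and uniqueness of the
canonical Brownian motion in non-simple conformal loop ensemble gaskets.
Preprint, 2025.

\end{thebibliography}
\end{document}
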